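\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\pd}{\partial}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\wt}{wt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
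\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{The Quantum McKay Correspondence in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $\C^*$-equivariant crepant resolution conjecture, in all genera, for $[\C^N/G]$ and every projective crepant resolution of $\C^N/G$, where $N$ is arbitrary and $G$ is any finite subgroup of $SL(N,\C)$. Neither a toric structure nor the hard Lefschetz condition is assumed. We use the factorization of spaces of arcs to express genus zero invariants of both spaces by one sequence of polynomials. We then recover both theories from this sequence by shift operators and Teleman's classification.
\end{abstract}

\section{Introduction}
Let $G\subset SL(N,\C)$ be finite and let $Y\to\C^N/G$ be a projective crepant resolution. The classical McKay correspondence reads the Betti numbers of $Y$ off the conjugacy classes of $G$, and is a theorem in every dimension \cite{Ba,DL}. Its quantum version is the crepant resolution conjecture of Ruan, Bryan--Graber \cite{BGr}, Coates--Iritani--Tseng \cite{CIT} and Coates--Ruan \cite{CR}. It predicts that the Gromov--Witten theories of $[\C^N/G]$ and $Y$ are analytic continuations of each other. Under the hard Lefschetz condition a change of variables should identify them. In general a Givental transformation is needed as well.

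Bryan and Gholampour \cite{BGh1,BGh2} made the genus zero prediction explicit for subgroups of $SU(2)$ and $SO(3)$. It was proved in type A by Coates, Corti, Iritani and Tseng \cite{CCIT}, for the tetrahedral and Klein four-groups in \cite{BGh3}, and in type D by Hu \cite{Hu}. For surfaces, higher genus was treated by Zhou \cite{Zh} in type A and recently by Brini and Ma \cite{BM} in type D. Li and Perroni \cite{LP} proved the cohomological version for all ADE surfaces. In higher dimension, the main known families are the toric quotients \cite{CIJ} and the symmetric powers of $\C^2$ \cite{BGr,PT}. These proofs depend on explicit formulae for at least one of the two theories.

In this article we prove the conjecture for every $N$, every $G$, every $Y$ and every genus (Theorem \ref{main}). Convergence and analytic continuation are part of the conclusion. In the hard Lefschetz case the two theories become equal after an affine change of variables (Corollary \ref{HL}). Two refinements are not obtained. We do not compute the coefficients of this affine map, which Hu's theorem gives in type D. Nor do we prove compatibility with Iritani's integral structures \cite{Ir1}, which is shown for type D surfaces in \cite{BM}.

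Since no formula is available for a general $Y$, we compare the two theories without computing either. We push their virtual classes forward to a space of arcs in $\C^N/G$. Crepancy makes the resulting classes top-dimensional. They are therefore determined by one multiplicity for each exceptional divisor, and these multiplicities are global coordinates on the K\"ahler moduli space. A moving lemma extends the comparison to arbitrary insertions.

The dimension count for arcs is that of the motivic McKay correspondence \cite{DL}. Our finite-dimensional models of arc spaces come from Drinfeld's Newton groupoids \cite{Dr}. The use of based maps and factorization follows \cite{FM,Bra}, and Lemma \ref{exp} is an analogue for cycles of a lemma on factorizable sheaves in \cite{Ok}. Shift operators are taken from \cite{BMO,Ir2}. Passing to higher genus by matching $R$-matrices is the strategy of \cite{BCR,PT,BM}.

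The article is arranged as follows. In section 2 we recall the quantum Riemann--Roch theorem and show that the shift operator normalizes the $R$-matrix. In section 3 we state the conjecture and our result. In section 4 we deduce the result from a polynomiality theorem. In section 5 we develop the calculus of factorizable cycles, and in section 6 we use it to prove the polynomiality theorem.

\section{Equivariant Gromov--Witten invariants and shift operators}
\subsection{Definition of the invariants}
Assume $G\ne1$. Put $V=\C^N$, $Z=V/G$ and $X=[V/G]$, and let $W$ denote either $X$ or $Y$. The torus $T=\C^*$ acts on $V$ by scalars, with weight $\lambda$. Let $E_1,\dots,E_m$ be the exceptional prime divisors of $Y$. As $Z$ is $\mathbb Q$-factorial, $Y$ is the blow-up of an ideal $\mathfrak a$, supported on the singular locus and defined by the valuations of the $E_i$. There are finitely many crepant valuations, so $T$ fixes them and acts on $Y$.

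Let $H_W$ be the equivariant Chen--Ruan cohomology of $W$, with its pairing $(\,,)$. It is a free $\C[\lambda]$-module. We grade it by half the real degree, and give $z$ degree one. If $h\in G$ has eigenvalues $e^{2\pi i\theta_j(h)}$ with $0\le\theta_j(h)<1$, then $\age h=\sum_j\theta_j(h)$. The module $H_X$ has a basis $e_h$ indexed by the $r$ conjugacy classes, with $\deg e_h=\age h$. The nonzero pairings are
\begin{equation}\label{pairX}
(e_h,e_{h^{-1}})=|C_G(h)|^{-1}\lambda^{-\dim V^h}.
\end{equation}
There are $m$ classes $h_1,\dots,h_m$ of age one (Theorem \ref{classical}).

For $X$ put $\tau_X=\sum x_ie_{h_i}$ and $\Lambda_X=\C[[x]]$, and omit all powers of $q$ below. For $Y$ put $\tau_Y=0$ and $q^\beta=\prod q_i^{E_i\cdot\beta}$. Choose a basis of $\bigoplus\mathbb ZE_i$ consisting of ample divisors. It gives monomial coordinates $Q_1,\dots,Q_m$ on the $q$-torus, and we put $\Lambda_Y=\C[[Q]]$. Let $\m$ be the maximal ideal of $\Lambda_W$ and $K_W$ its fraction field. Thus $q^\beta\in\m$ for effective $\beta\neq0$.

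The \emph{ancestor classes} are defined by virtual localization \cite{AGV,GP}:
\[
\Omega^W_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_{\beta,k}\frac{q^\beta}{k!}\,
\mathrm{st}_*\Big(\prod_{i\le n}\mathrm{ev}_i^*\alpha_i\prod_{i>n}\mathrm{ev}_i^*\tau_W\cap[\overline M_{g,n+k}(W,\beta)]^{\rm vir}\Big),
\]
where $\mathrm{st}$ is the map to $\overline M_{g,n}$. The fundamental solution at $\tau$ is given by
\[
(M(\tau)\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta,k}\frac{q^\beta}{k!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\alpha'}{z-\psi}\Big\rangle_{0,k+2,\beta}.
\]
It satisfies $z\pd_\alpha M=M\circ(\alpha*_\tau)$ and preserves $\langle\alpha,\alpha'\rangle=(\alpha(-z),\alpha'(z))$. Put $q^{E/z}=\exp(\sum E_i\log q_i/z)$ and $L_W=q^{E/z}M(\tau_W)$. The small quantum connection $\nabla=L_W^{-1}\circ z\,d\circ L_W$ is
\[
z\,d+\sum(e_{h_i}*)\,dx_i\quad\text{for }X,\qquad z\,d+\sum(E_i*)\,d\log q_i\quad\text{for }Y.
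\]

\subsection{Quantum Riemann--Roch and the shift operator}
The fixed locus $W^T$ is $BG$ or a smooth projective scheme. The superscript ``un'' refers to its Gromov--Witten theory, and ``tw'' to the twist of that theory by the inverse Euler class of the normal bundle. Let $\mu_j\lambda+\eta_j$ be the Chern roots of this bundle. Then $\sum\mu_j=N$ on every component, since the volume form has weight $N$. The Stirling series
\[
\gamma(y)=\exp\Big(\frac{y\log y-y}{z}+\frac{\log y}2+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\frac{z^{2k-1}}{y^{2k-1}}\Big)
\]
satisfies $\gamma(y)=y\gamma(y-z)$. Let $\Delta$ be multiplication by $\prod_j\gamma(\mu_j\lambda+\eta_j-\theta_jz)$ on each sector of $W^T$, where $\theta_j=0$ for $Y$. It carries the untwisted pairing $\langle\,,\rangle$ to the twisted one. Combined with the ancestor--descendant relation \cite{KM}, the quantum Riemann--Roch theorem reads as follows.

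\begin{theorem}[\cite{CG,Ts}]\label{QRR}
There are an invertible change of variables $\tau\mapsto\tau'$, independent of $z$, and an invertible matrix $B(z)$ of power series in $z$ such that
\[
M^{\rm tw}(\tau)B=\Delta M^{\rm un}(\tau').
\]
The quantization of $B(-z)$ carries the untwisted ancestor theory at $\tau'$ to the twisted one at $\tau$.
\end{theorem}

The terms of $\tau'$ containing $\log\lambda$ are interpreted by the string and divisor equations. For $X$ we have $M=M^{\rm tw}$, and $M^{\rm un}(\tau')=\mathrm{diag}(e^{u_\rho/z})$ in the basis of idempotents of the centre of $\C[G]$. The $u_\rho$ are coordinates, and the quantum product of $X$ is semisimple once $\lambda$ is inverted.

Let $\sigma$ be the substitution $\lambda\mapsto\lambda-z$. On localized cohomology define
\begin{equation}\label{shift}
\cS=q^{-E/z}\Delta\,\sigma\,\Delta^{-1}q^{E/z},\qquad \bS(\tau)=M(\tau)^{-1}\cS M(\tau).
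\end{equation}
Here $\tau$ is a combination of elements of $H_W$ with coefficients fixed by $\sigma$. The matrix of $\cS$ is rational in $\lambda,z$, of degree $N$. For example $\cS e_h=\prod_j(\lambda-\theta_j(h)z)\,e_h$. From (\ref{shift}) we get
\begin{equation}\label{unitary}
\langle\bS^{-1}\alpha,\bS\alpha'\rangle=\sigma\langle\alpha,\alpha'\rangle.
\end{equation}

\begin{proposition}\label{poly}
The Taylor coefficients of $\bS(\tau)$ preserve $H_W[z]$.
\end{proposition}
\begin{proof}
For $Y$, the operator $\cS$ is, up to a monomial in $q$, the shift operator on the Givental space of \cite[\S3]{Ir2}. It is proved there that $M$ intertwines it with an operator defined without localization. For $X$, the coefficients of $M^{\pm1}$ lie in $\C[\lambda,z^{-1}]$. Theorem \ref{QRR} gives $\bS=Be^{-u/z}\sigma e^{u/z}B^{-1}$, which has no pole at $z=0$.
\end{proof}

\subsection{Higher genus}
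We write $R.\Omega$ for the unit-preserving Givental action on cohomological field theories, with the conventions of \cite{PPZ}. Consider a semisimple theory with normalized idempotents $\varepsilon_\rho$. By Teleman's theorem \cite{Te}, it is the transform of its topological part by a unique symplectic $R=1+O(z)$. We call $f_\rho(z)=R(-z)\varepsilon_\rho$ its \emph{frame}. As $\tau$ varies, $\nabla f_\rho=du_\rho\cdot f_\rho$, where the $u_\rho$ are canonical coordinates. On smooth curves,
\begin{equation}\label{smooth}
\Omega_{g,2}(\alpha,\alpha')|_{M_{g,2}}=\sum_\rho(\alpha,f_\rho(\psi_1))\,(\alpha',f_\rho(\psi_2))\,k_{g,\rho}(\kappa_1,\kappa_2,\dots),
\end{equation}
with $k_{g,\rho}(0)\ne0$. The classes $\psi_i,\kappa_j$ are algebraically independent as $g\to\infty$ \cite{Lo}. So an expression of the form (\ref{smooth}) determines the frame.

\begin{proposition}\label{frame}
Suppose that the product of $W$ at $\tau_W$ is semisimple. Then there are nonzero $y_\rho$, independent of $\lambda$ and $z$, such that
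\begin{equation}\label{eigen}
\bS f_\rho=y_\rho\exp\Big(\frac Nz\int_{\lambda-z}^\lambda\log t\,dt\Big)f_\rho .
\end{equation}
\end{proposition}
\begin{proof}
Expand the coefficients of $M$ at $z=0$. We first find a change of variables $\tau\mapsto\tau^{\rm tw}$ and a power series $A(z)$ with
\begin{equation}\label{loc}
M(\tau)A=M^{\rm tw}(\tau^{\rm tw}),\qquad f_\rho=Af_\rho^{\rm tw}.
\end{equation}
For $X$ take $A=1$. For $Y$ we use Givental's localization argument \cite{Gi}, as arranged in \cite{CGT}.

Consider a fixed stable map whose stabilization lies in $M_{g,2}$, with $g\ge2$. Its genus $g$ component maps to $Y^T$. Let $C_0$ be the largest connected subcurve which contains this component and maps to $Y^T$. The rest of the curve consists of rational trees. The smoothing of a node joining a tree to $C_0$ has nonzero weight. So the localization formula splits at these nodes, whether or not the orbits of $T$ are isolated. Summing over trees gives a twisted descendant class with a background insertion $\mathbf t(\psi)$ and two further insertions $\alpha(\psi),\alpha'(\psi)$. None of them depends on $g$.

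The same sums of trees occur in the localization of $M(\tau,-z)\alpha$. They exhibit it as the tangent vector to the twisted Lagrangian cone at $\mathbf t$ with nonnegative part $\alpha(z)$. That tangent space is the image of the power series under $M^{\rm tw}(\tau^{\rm tw},-z)$, for a point $\tau^{\rm tw}\equiv\tau\bmod\m$. This defines $A^{-1}$ and proves the first identity. It follows that $A$ preserves $\langle\,,\rangle$. Differentiating in $\tau$ shows that $A(0)$ conjugates the two algebras of multiplication operators, so the twisted theory is semisimple.

The ancestor--descendant relation replaces $\alpha(\psi)$ by $A(-\psi)^{-1}\alpha$. It replaces $\mathbf t$ by $\tau^{\rm tw}$ and a translation, which on $M_{g,2}$ changes only the factors $k_{g,\rho}$. Thus (\ref{smooth}) holds for $Y$ with the vectors $Af_\rho^{\rm tw}$, which proves (\ref{loc}).

By Theorem \ref{QRR}, $f_\rho=ABf_\rho^{\rm un}(\tau')$. Absorb the $\lambda$-dependent part of $q^{E/z}$ into $\tau'$ by the string equation. Then
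\[
(AB)^{-1}\bS\,AB=M^{\rm un}(\tau')^{-1}\sigma M^{\rm un}(\tau')=\exp\big(-z\pd_\lambda-(\pd_\lambda\tau')*\big).
\]
The untwisted frame depends on $\lambda$ only through $\tau'$. Hence $\bS f_\rho=e^{(\sigma u_\rho-u_\rho)/z}f_\rho$, where $u_\rho=u_\rho(\tau')$. At $z=0$ the eigenvalue is $e^{-\pd_\lambda u_\rho}$, and by homogeneity it has the form $y_\rho\lambda^N$. Integration gives (\ref{eigen}).
\end{proof}

\section{McKay correspondence and the crepant resolution conjecture}
\subsection{The classical correspondence}
\begin{theorem}[\cite{IR,Ba}]\label{classical}
The divisors $E_i$ correspond bijectively to the conjugacy classes of age one. The odd cohomology of $Y$ vanishes, and $\dim H^{2i}(Y)$ is the number of conjugacy classes of age $i$. In particular $H_Y$ has rank $r$.
\end{theorem}

\subsection{The quantum correspondence}
We state the conjecture of \cite{CIT,CR} in terms of ancestor classes. Convergence is meant coefficientwise in $\lambda$ and $z$.

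\begin{conjecture}\label{conj}
The series $\Omega^W_{g,n}$ and $M(\tau_W)$ converge near $x=0$, respectively $Q=0$. After analytic continuation and a change of variables $q=q(x)$, there is a graded $\C[\lambda,z]$-linear isomorphism
\[
\Theta(z):H_X[z]\longrightarrow H_Y[z],
\]
depending meromorphically on $x$, with the following properties.
\begin{enumerate}
\item $\Theta$ preserves $1$ and $\langle\,,\rangle$, and intertwines the connections $\nabla$.
\item $\Theta(0)$ is an isomorphism of quantum cohomology rings.
\item If the state spaces are identified by $\Theta(0)$, then $\Omega^Y=\Theta(-z).\Omega^X$ in all genera.
\end{enumerate}
\end{conjecture}

By the first property, $\mathbb U=L_Y\Theta L_X^{-1}$ is symplectic and independent of $x$. The descendant potentials are obtained from the ancestor potentials by quantizing $L_W$ \cite{KM,CG}. So the third property is the ancestor form of the statement that the quantization of $\mathbb U$ relates the two total descendant potentials.

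\begin{theorem}\label{main}
Conjecture \ref{conj} holds for every $N$, every finite $G\subset SL(N,\C)$ and every projective crepant resolution $Y$ of $\C^N/G$.

More precisely, there is a proper algebraic subset $\Sigma\subset\C^m$, not containing $0$, such that both theories continue meromorphically along every path in $\C^m\setminus\Sigma$. The $x_i$ are local coordinates at $0$, and the $Q_i$ are local coordinates at a toric boundary point of $(\C^*)^m$. Any path between these regions may be used, and $\Theta$ also intertwines the shift operators.
\end{theorem}

\begin{corollary}\label{HL}
Suppose that $\age h=\age h^{-1}$ for all $h\in G$. Then $\Theta$ is independent of $z$ and $x$, the map $x\mapsto\log q$ is an affine isomorphism, and for all $g,n$
\[
\Omega^Y_{g,n}(\Theta\alpha_1,\dots,\Theta\alpha_n)=\Omega^X_{g,n}(\alpha_1,\dots,\alpha_n).
\]
\end{corollary}

\section{Reconstruction from a sequence of polynomials}
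\subsection{The polynomiality theorem}
Regard a general $v\in V$ as a point of $W$, and let $o=\lim_{t\to0}tv\in W$. The tangent weights $\mu_j$ at $o$ are nonnegative. For $X$, restriction to $o$ takes the coefficient of $e_1$. For an integer $s\ge1$ put
\[
\varpi_s(\alpha)=\frac{(q^{E/z}\alpha)|_{o,\ \lambda=sz}}{\prod_j(\mu_js)!\,z^{\mu_js}},\qquad c^W_s(\tau)=\varpi_s\big(M(\tau)1\big).
\]
The substitution $\lambda=sz$ is defined on $M(\tau)\alpha|_o$. Indeed, by localization its denominators are products of $\lambda$, $z$ and terms $z+\mu_j\lambda/k$ with $k>0$. Formula (\ref{shift}) gives
\begin{equation}\label{step}
\varpi_s\circ\cS=\varpi_{s-1}\qquad(s\ge2).
\end{equation}
Let $H_Y^{\rm alg}\subset H_Y$ be the submodule spanned by equivariant algebraic classes, and put $H_X^{\rm alg}=H_X$. We prove the following in section 6.

\begin{theorem}\label{polynomiality}
There are variables $a_1,\dots,a_m$, finitely many graded variables $b_k$, and polynomials $c_s(a,b)\in\C[z^{\pm1}][a,b]$ such that, for both $W=X$ and $W=Y$,
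\[
c_s(a^W,b)=c_s^W\big(\tau_W+t^W(b)\big)\qquad\text{for all }s\ge1.
\]
Here $a^W$ and $t^W$ do not depend on $s$, and satisfy the following.
\begin{enumerate}
\item[(i)] $a_i^X\in x_i+\m^2$ and $a_i^Y\in q_i(1+\m)$.
\item[(ii)] $t^W=\sum_kb_kt^W_k+O(b^2)$ is a power series in $b$, homogeneous of degree one. Each coefficient lies in $H_W[z]\otimes\Lambda_W$ after multiplication by a monomial in $q$.
\item[(iii)] For suitable $k$ and suitable such monomials, the reductions of the $t_k^W$ modulo $\m$, together with $1$, form a basis of $H_W^{\rm alg}$.
\end{enumerate}
\end{theorem}

\begin{example}
For $G=\{\pm1\}\subset SL(2,\C)$, the toric mirror formulae \cite{CCIT} give $c_1(a,0)=(1+a^2/2)/z^2$, with $a^X=2\sin(x/2)$ and $a^Y=q+q^{-1}$. Since $Q=q^{-2}$, the equation $a^X=a^Y$ gives the familiar substitution $Q=-e^{\pm ix}$.
\end{example}

\subsection{The common module}
By (i), the field $K=\C(a)$ embeds in both $K_X$ and $K_Y$. For a field $K'\supset K$ put $\cR_{K'}=K'[\lambda,z][[b]]$. Consider sequences in $K'[z^{\pm1}][[b]]$ indexed by $s$, modulo sequences of finite support. They form an $\cR_{K'}$-module, on which $\lambda$ acts by $sz$. We let $\sigma$ act by $s\mapsto s-1$. For $\alpha\in H_W\otimes_{\C[\lambda]}\cR_{K_W}$ define the sequence
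\[
\ell_W(\alpha)_s=\varpi_s\big(M(\tau_W+t^W)\alpha\big).
\]
Write $\pd_k=\pd/\pd b_k$ and $c=(c_s)$. By (\ref{step}) and the differential equation of $M$,
\begin{equation}\label{ell}
\ell_W(1)=c,\qquad z\pd_k\ell_W(\alpha)=\ell_W(z\pd_k\alpha+\pd_kt^W*\alpha),\qquad\sigma\ell_W(\alpha)=\ell_W(\bS\alpha).
\end{equation}
In the same way $z\pd/\pd a_i$ preserves the image of $\ell_W$, and corresponds to $\nabla$ at $b=0$.

\begin{lemma}\label{inj}
The map $\ell_X$ is injective.
\end{lemma}
\begin{proof}
Suppose that $\ell_X(\alpha)=0$ and $\alpha\neq0$. At each order in $b$, clear denominators in $\C[[x]]$. The Taylor coefficients of the $e_1$-component of $M\alpha$ are then polynomials in $\lambda$ vanishing at $sz$ for all large $s$. So this component is zero. Every primitive idempotent of the centre of $\C[G]$ has a nonzero coefficient of $e_1$. Theorem \ref{QRR} therefore gives a nontrivial relation
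\[
\sum_\rho\alpha_\rho e^{u_\rho/z}=0,\qquad u_\rho=u_\rho(\tau_X+t^X),
\]
whose coefficients $\alpha_\rho$ contain no negative powers of $z$.

Take such a relation with the fewest terms, and let $\rho\neq\rho'$ occur in it. Apply $z\pd_k$ and eliminate the term $\rho'$. Minimality gives
\[
\alpha_\rho\alpha_{\rho'}\,\pd_k(u_\rho-u_{\rho'})=z(\alpha_\rho\pd_k\alpha_{\rho'}-\alpha_{\rho'}\pd_k\alpha_\rho).
\]
Comparing orders in $z$, we find $\pd_k(u_\rho-u_{\rho'})\equiv0\bmod z$. Thus $du_\rho-du_{\rho'}$ kills every $t_k^X|_{z=0}$. It also kills $1$, by the string equation. These vectors span the tangent space by (iii). This is impossible, as the $u_\rho$ are coordinates.
\end{proof}

\begin{proposition}\label{module}
There is a free graded $K[\lambda,z]$-module $\cH$, with an element $c$, a connection in $a$, an operator $\sigma$ and a product on $\cH/z\cH$, together with graded isomorphisms
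\[
\Theta_W:\cH\otimes_KK_W\longrightarrow H_W[z]\otimes K_W\qquad(W=X,Y)
\]
carrying these to $1$, $\nabla$, $\bS$ and $*$. Moreover $H_Y^{\rm alg}=H_Y$.
\end{proposition}
\begin{proof}
Let $c^1,\dots,c^r$ consist of $c$ and the sequences $z\pd_kc$, for the indices $k$ given by (iii) for $X$. They are the images under $\ell_X$ of $1$ and the $\pd_kt^X$. These vectors form a basis, because at $b=0$ their determinant has degree zero and is nonzero modulo $\m$. So the $c^j$ are independent over $\cR_{K_X}$. Their span contains all $z\pd_kc$ and is stable under $z\pd_k$, $z\pd/\pd a_i$ and $\sigma$, by (\ref{ell}) and Proposition \ref{poly}.

All these sequences are defined over $K$. We may therefore apply any $K$-linear map $K_W\to K$ to the coefficients of a relation among them. It follows that $\cM=\bigoplus_j\cR_Kc^j$ contains all $z\pd_kc$ and is stable under the same operators. It also follows that the $c^j$ stay independent over $\cR_{K_Y}$.

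Now each $c^j$ is the image under $\ell_Y$ of an element of $H_Y^{\rm alg}\otimes\cR_{K_Y}$. Since $H_Y$ has rank $r$ and $\cR_{K_Y}$ is a domain, $\ell_Y$ is injective and $H_Y^{\rm alg}$ has rank $r$. By localization, all cohomology classes of $Y^T$ are algebraic. The Bia\l ynicki-Birula decomposition then gives $H_Y^{\rm alg}=H_Y$. By (iii), the vectors $1$ and $\pd_kt^Y$ generate $H_Y\otimes\cR_{K_Y}$.

Thus $\ell_W$ is an isomorphism onto $\cM\otimes\cR_{K_W}$ for both $W$. Put $\cH=\cM/(b)\cM$, and let $\Theta_W$ be the reduction of $\ell_W^{-1}$. The operators $z\pd_k$ are linear modulo $z$, and act on $\cH/z\cH$ as $t_k^W*$. Together with the identity they span the algebra of multiplication operators. So the two products come from one product with unit $c$.
\end{proof}

In particular the product of $Y$ is semisimple, and Proposition \ref{frame} applies to $Y$.

\subsection{The pairing and the frame}
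\begin{lemma}\label{pairing}
The pairings $\langle\,,\rangle$ of $X$ and $Y$ come from one pairing on $\cH$.
\end{lemma}
\begin{proof}
Consider the pairings on $\cH$ of degree $-N$, with values in $\lambda^{-N}K[\lambda,z]$ and sesquilinear in $z$, which satisfy (\ref{unitary}) and are invariant under the product modulo $z$. They are the solutions of a finite linear system over $K$. Each $W$ gives a solution over $K_W$, with $\langle1,1\rangle=|G|^{-1}\lambda^{-N}$. So it suffices to show that the solution space has dimension at most one.

Over $K_X$ write a solution as $\langle\alpha,\Pi\alpha'\rangle_X$. Then $\Pi$ has degree zero and commutes with $\bS$, and $\Pi|_{z=0}$ is a multiplication operator. These equations have coefficients in $\C[[x]]$. By semicontinuity we may put $x=0$, where $\bS=\cS$. A nonzero entry of $\Pi$ then satisfies
\[
\frac{\Pi_{h'h}(\lambda)}{\Pi_{h'h}(\lambda-z)}=\prod_j\frac{\lambda-\theta_j(h')z}{\lambda-\theta_j(h)z}.
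\]
The left side has equally many zeros and poles in each class modulo $z\mathbb Z$. So $h$ and $h'$ have the same eigenvalues. Then $\Pi_{h'h}$ is periodic and of degree zero, hence constant. Only the identity of $G$ has all eigenvalues $1$, so $\Pi1$ is a multiple of $1$. Since $\Pi=\Pi|_{z=0}$ is multiplication by $\Pi1$, it is a scalar.
\end{proof}

\begin{lemma}\label{frames}
There are vectors $f_\rho\in\cH\otimes\overline K(\lambda^{1/2})[[z]]$ such that $\Theta_Wf_\rho$ is the frame of $W$, for both $W$.
\end{lemma}
\begin{proof}
The normalized idempotents and the $y_\rho$ are determined by $\cH$. Both frames are homogeneous, by uniqueness in Teleman's theorem. By Proposition \ref{frame}, their coefficients solve the same linear equations (\ref{eigen}) over $\overline K$, with the same leading terms. It suffices to show that the solution is unique.

Two solutions differ by a matrix $U=1+O(z/\lambda)$, a power series in $z/\lambda$, with $y_{\rho'}\sigma U_{\rho'\rho}=y_\rho U_{\rho'\rho}$. Suppose that an entry of $U-1$ begins with a nonzero multiple of $(z/\lambda)^j$, where $j\ge1$. Order $j$ of the equation gives $y_\rho=y_{\rho'}$. Order $j+1$ then gives $j=0$, a contradiction.
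\end{proof}

\subsection{Analytic continuation}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A$ be the connection matrix of $\cH$ in the basis $c^j$, and let $\Sigma$ be its polar locus. The matrix $I_W=L_W\Theta_W$ satisfies
\begin{equation}\label{ode}
z\,dI_W=I_W\mathcal A.
\end{equation}
By homogeneity we may put $z=1$. Modulo any power of $\lambda$, (\ref{ode}) is then a system of finite rank with rational coefficients.

The matrix $\Theta_X$ is invertible over $\Lambda_X[\lambda,z]$, and $\Lambda_X=\C[[a]]$. So the coefficients of $\mathcal A$ lie in $K\cap\C[[a]]$. Hence $0\notin\Sigma$, and $I_X$ converges.

For $Y$, let $\tilde Q_j$ be the monomial $Q_j$ with $a$ in place of $q$. By (i), $\tilde Q_j/Q_j$ is a unit and $\Lambda_Y=\C[[\tilde Q]]$. Use the basis given by (iii) for $Y$, again with $a$ in place of $q$ in the monomial factors. In this basis $\Theta_Y$ is invertible over $\Lambda_Y[\lambda,z]$. So near $\tilde Q=0$ the system (\ref{ode}) has only logarithmic poles, along the divisors $\tilde Q_j=0$. The matrix $a^{-E/z}I_Y$ is a formal power series solving a linear system with logarithmic poles, and therefore converges.

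It follows that both $I_W$ continue along every path in $\C^m\setminus\Sigma$. So do $x$ and $\log q$, since the coefficient of $z^{-1}$ in $I_W(c)=L_W1$ is $\sum x_ie_{h_i}$, respectively $\sum E_i\log q_i$.

The matrix $\Theta_W^{-1}$ is the unique graded polynomial matrix with $I_W\Theta_W^{-1}=1+O(z^{-1})$. By homogeneity this is a finite linear system. Cramer's rule shows that $\Theta_W$, and hence $L_W$, is meromorphic. By Lemma \ref{frames}, Teleman's formula expresses $\Omega^W_{g,n}$ through $\Theta_W$ and the $f_\rho$. It is invariant under permutations and sign changes of the $f_\rho$, so it is rational in $a$ and the entries of $\Theta_W$. This gives its continuation. It also gives convergence, since a formal power series which is a quotient of convergent ones converges.

Finally put $\Theta=\Theta_Y\Theta_X^{-1}$. Proposition \ref{module} and Lemma \ref{pairing} give the first two properties and the compatibility with $\bS$. Lemma \ref{frames} gives $R^Y(z)=\Theta(-z)R^X(z)$ under the identification $\Theta(0)$. This is the third property.
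\end{proof}

\begin{proof}[Proof of Corollary \ref{HL}]
The operator $\Theta(0)^{-1}\Theta(z)$ and its inverse are graded and polynomial, so neither raises the age. It preserves $\langle\,,\rangle$, and (\ref{pairX}) now pairs only classes of equal age. So it does not lower the age either. Its entries thus have degree zero, and it is the identity.

Since $\Theta$ is independent of $z$, the coefficient of $z$ in $\nabla\Theta=\Theta\nabla$ gives $d\Theta=0$. Applying the same identity to $1$ gives $\sum E_i\,d\log q_i=\sum\Theta(e_{h_i})\,dx_i$. The Givental transformation reduces to the identification $\Theta(0)$.
\end{proof}

\section{Some calculus of factorizable cycles}
\subsection{Cycles and relations}
Let $\bT=T\times\C^*$, where the second factor rotates the line $\A^1$, with coordinate $w$, with weight $z$. The stacks of this section are disjoint unions of $\bT$-stacks of finite type, whose stabilizers have unipotent identity components.

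A \emph{cycle} is a locally finite $\C[\lambda,z]$-combination of invariant integral closed substacks $S$. A \emph{relation} is such a combination of pairs $(S,\varphi)$, where $\varphi$ is a nonzero rational eigenfunction on $S$. Its \emph{boundary} is
\[
\pd(S,\varphi)=\operatorname{div}\varphi-\chi S,
\]
where $\chi$ is the weight of the line to which $\varphi$ maps equivariantly. Boundaries vanish in equivariant Chow groups. For schemes, cycles modulo boundaries are exactly these groups \cite{Bri}.

\begin{lemma}\label{homotopy}
Let $\cN'\to\cN$ be an equivariant torsor under a vector bundle stack. Every cycle on $\cN'$ is the sum of a boundary and the pull-back of a cycle on $\cN$.
\end{lemma}
\begin{proof}
Relations extend by closure. By Noetherian induction we may thus take $\cN$ integral and shrink it. By taking norms we may also pass to a finite \'etale cover, equivariant for a finite cover of $\bT$. So we may assume that $\cN$ is a gerbe over a variety with unipotent stabilizers.

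After shrinking, $\cN'$ is a gerbe over a torsor under a vector bundle, and has the same cycles and functions as that torsor. By unipotence, the bundle generically has a filtration whose quotients are trivialized by eigensections. This reduces us to a torsor under a trivial line bundle. A proper integral substack dominating the base is then generically cut out by a unique monic polynomial in a fibre coordinate. By uniqueness this polynomial is a global eigenfunction, and it gives the required relation.
\end{proof}

\subsection{Exponentials}
Identify $\A^d$ with the monic polynomials $p(w)$ of degree $d$. A \emph{factorization space} is a family $\cN_d\to\A^d$, equivariant for $\bT$ and for translations of $w$, with $\cN_0$ a point and with the following structure. Over the coprime pairs $(p,p')$, the product $\cN_d\times\cN_{d'}$ is identified with the pull-back of $\cN_{d+d'}$ along the \'etale map $(p,p')\mapsto pp'$. These identifications are equivariant, commutative and associative. We write $\operatorname{res}$ for the resulting pull-back of cycles.

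Let $\cN^0$ be the part lying over the polynomials $w^d$ with $d\ge1$. Cycles on $\cN^0$ are called \emph{primitive}. We identify them with the translation-invariant cycles which they sweep out. Given primitive integral cycles $S_1,\dots,S_k$, translate them to $k$ distinct variable points and map their product to $\cN$. The closure of the image, multiplied by the generic degree of the map, is denoted $S_1\star\dots\star S_k$. For a primitive cycle $P$ put $\Exp P=\sum_kP^{\star k}/k!$.

\begin{lemma}\label{exp}
Let $\Xi$ be a translation-invariant cycle, with primitive part $\Xi^0$.
\begin{enumerate}
\item If $\Xi_0=1$ and $\operatorname{res}\Xi=\Xi\times\Xi$, then $\Xi=\Exp\Xi^0$.
\item If $\operatorname{res}\Xi=\Xi\times\Exp P+\Exp P\times\Xi$, then $\Xi=\Xi^0\star\Exp P$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case the right side satisfies the same identity as $\Xi$ and has the same primitive part. In the lowest degree $d$ where the two differ, their difference vanishes wherever $p$ has two distinct roots. So it is primitive, hence zero.
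\end{proof}

Let $\omega=(S,\varphi)$ be a relation on $\cN^0$. The norm of $\varphi$ is a function on each $S\star S_1\star\dots\star S_k$. This defines a relation $\omega\star\Exp P$, and we extend linearly in $\omega$. Boundaries commute with products and \'etale pull-backs. So Lemma \ref{exp} gives a primitive cycle $\pd_P\omega$ with
\begin{equation}\label{dP}
\pd(\omega\star\Exp P)=\pd_P\omega\star\Exp P.
\end{equation}
If $\omega$ lies over $w^d$, then $\pd_P\omega-\pd\omega$ lies over higher powers of $w$.

\begin{lemma}\label{flow}
The equation $dP/d\epsilon=\pd_P\omega$ has a unique solution with given initial value. It is polynomial in $\epsilon$ for each $d$, and the Chow class of $\Exp P$ does not depend on $\epsilon$.
\end{lemma}
\begin{proof}
The part of $\pd_P\omega$ over $w^d$ involves only the parts of $P$ over lower powers of $w$. So we can integrate recursively. By (\ref{dP}), the derivative of $\Exp P$ is a boundary.
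\end{proof}

We call the passage from $\epsilon=0$ to $\epsilon=1$ the \emph{flow} of $\omega$.

\section{Polynomiality of $c_s$}
\subsection{The Newton groupoid}
Choose a homogeneous system of parameters $\xi_1,\dots,\xi_N\in\C[Z]$, and a homogeneous $\xi_0$ separating the points of a general fibre of $(\xi_1,\dots,\xi_N)$. If $G$ contains $e$ scalars, a general invariant of large degree congruent to $e$ modulo $\prod_{i\ge1}\deg\xi_i$ will do. Then $Z$ is the normalization of a hypersurface $\Phi(\xi)=0$. Put $\delta=\pd\Phi/\pd\xi_0$. It vanishes on the singular locus of $Z$, and $\delta\,\C[Z]\subset\C[\xi]$.

Fix a large integer $l$. Following \cite{Dr}, consider the pairs $(\xi,\zeta)$, with $\xi$ on the hypersurface and $\zeta\in\A^{N+1}$, such that the point
\begin{equation}\label{newton}
\xi_0'=\xi_0+\delta^{l-1}\zeta_0,\qquad\xi_i'=\xi_i+\delta^l\zeta_i\quad(i\ge1)
\end{equation}
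satisfies $\delta^{-l}\Phi(\xi')=0$ and $\delta(\xi')/\delta\ne0$. Both expressions are regular in $(\xi,\zeta)$, and the second is the $\zeta_0$-derivative of the first. These pairs form a smooth affine groupoid with source $\xi$ and target $\xi'$. Its normalization $\Gamma$ is a smooth $T$-equivariant groupoid on $Z$. Over $\delta\neq0$ it is the groupoid of all pairs of points. Over $\delta=0$ it is a group scheme with fibres $\mathbb G_a^N$.

The two pull-backs to $\Gamma$ of a function on $Z$ agree modulo $\delta^{l-3}$, and $\mathfrak a$ contains a power of $\delta$. So for large $l$ the groupoid preserves $\mathfrak a$ and lifts to $Y$. It lifts to $X$ because $X$ is the canonical smooth stack of $Z$, whose formation commutes with smooth base change. For large $l$ it fixes every point of the divisor $D_W=\{\delta=0\}\subset W$.

Put $\cZ=[Z/\Gamma]$ and $\cW=[W/\Gamma]$. The stack $\cW$ is smooth and $\cW\to\cZ$ is proper. In both stacks the locus $\delta\ne0$ is a single open point. On $W$ the tangent complex $T_\cW$ is $[\mathfrak g\to T_W]$, in degrees $-1$ and $0$, where $\mathfrak g$ is the Lie algebroid of $\Gamma$. By crepancy, $\det T_\cW$ is the pull-back of a line bundle on $\cZ$ which \emph{does not depend on $W$}.

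\subsection{Arcs and primitive cycles}
Let $\cL_d$ be the stack of maps $f:\PP^1\to\cZ$ which send $\infty$ to the open point and meet $\{\delta=0\}$ in a divisor of degree $d$. It is algebraic and locally of finite type \cite{HR}. It is an algebraic space, since automorphisms of $f$ are generically trivial. Maps with disjoint divisors glue along the open point, so $\cL$ is a factorization space.

Let $\nu(f)$ be the degree on $f$ of the line bundle just defined. It is additive under factorization. We grade primitive cycles by
\[
\deg O=\nu-1-\dim O\qquad(O\subset\cL^0\text{ integral}).
\]

Let $\cU$ be the space of representable maps $f$ to $\cW$ from $\PP^1$, with at most one stacky point, placed at $w=0$, such that $\infty$ goes to the open point. Restriction to the $n$-th infinitesimal neighbourhood of $w=0$ maps $\cU$ to the stack of $n$-jets, twisted or not. Let $J_n$ be the substack of jets centred over $\delta=0$. The complex $f^*T_\cW$ is an injection of bundles of equal rank, so it is a torsion sheaf and has no $H^1$. Hence $\cU$ is smooth of dimension $\nu-\age$, and \emph{the jet maps are smooth}.

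\begin{lemma}\label{arcs}
Each $\cL_d$ is of finite type. The primitive integral cycles of $\cL$ are in bijection $S\mapsto O_S$ with the invariant integral substacks $S\subset J_n$, each identified with its preimages for larger $n$. We have
\[
\deg O_S=\age+\operatorname{codim}S-1,
\]
where the codimension is taken among all jets with the given twisting. If $\deg O_S$ is bounded, so is $d$.
\end{lemma}
\begin{proof}
By the valuative criterion, a point of $\cL^0$ has a unique lift to $\cU$. Every jet is the jet of an algebraic arc, which can be glued to the constant map to the open point. By (\ref{newton}), two arcs on which $\delta$ has order $d$ are joined by an arc of $\Gamma$ once they agree to high enough order. So for $n\gg d$, the geometric points of $\cL^0_d$ correspond bijectively to the $n$-jets on which $\delta$ has order $d$.

Since the jet map is smooth, this gives the bijection and the formula. It also shows that $\cL_d^0$ is quasi-compact, and hence so is $\cL_d$ by factorization.

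For the last claim take $W=X$. The codimension of the condition $\operatorname{ord}\delta\ge d$ on $h$-twisted arcs tends to infinity with $d$. To see this, degenerate $\delta$ to one of its monomials in eigencoordinates of $h$, for which the claim is clear.
\end{proof}

In particular all degrees are nonnegative. Each component of $\{\delta=0\}\subset Z$ gives a cycle of degree zero; let $O_0$ be their sum. The remaining cycles $O_1,\dots,O_m$ of degree zero correspond to the $E_i$ if we take $W=Y$, and to the $h_i$ if we take $W=X$. We number the $h_i$ accordingly and put
\[
P_a=O_0+\sum_{i=1}^ma_iO_i.
\]

For $W=Y$ let $\wt(O)=\prod q_i^{\operatorname{ord}E_i}$, with orders taken on the generic arc of $O$. For $W=X$ let $\wt(O)=1$. Put $\tilde O=\wt(O)O$. Let $\cP$ be the $\Lambda_W[\lambda,z]$-span of the $\tilde O$, completed $\m$-adically in each degree. By Lemma \ref{arcs}, each degree involves finitely many values of $d$ and of $\wt$. This makes the sums below converge.

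\subsection{The virtual class is an exponential}
A \emph{type} $F$ is either a $T$-invariant integral closed substack of $D_W$ or, for $W=X$, a twisted sector. It has a class $[F]\in H_W$, of degree $|F|$. It is also a cycle in $J_0$, so it defines $O_F$.

Let $\cG_d$ parametrize a point of $\cL_d$ together with a genus zero twisted stable map $C\to\cW\times_\cZ\PP^1$ of degree one over $\PP^1$. The markings are unordered and each has a type. An ordinary marking $p_i$ of type $F$ must map to $[F/\Gamma]$, and the type of a twisted marking is its sector. Once the numbers $E_i\cdot\beta$ and the types are fixed, this is a Deligne--Mumford stack, proper over $\cL_d$ \cite{AV}. We call the components of $C$ contracted in $\PP^1$ \emph{bubbles}. All bubbles and markings lie over $\delta=0$, so $\cG$ is a factorization space.

Let $\mathfrak M$ be the smooth stack of the marked curves $C\to\PP^1$. The derived push-forward of $\mathcal O_C$ is $\mathcal O_{\PP^1}$, so every deformation of $C\to\cZ$ factors through $\PP^1$. Hence $\cG$ has the usual obstruction theory for maps $f:C\to\cW$. Relative to $\mathfrak M$ and the stacks $[F/\Gamma]$ at the ordinary markings, it is given by
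\[
R\Gamma\big(C,f^*T_\cW(-\textstyle\sum p_i)\big).
\]
This complex has amplitude $[0,1]$, because $\mathfrak g$ is trivial on the bubbles and injects into $T_W$ on the main component. It is a direct sum of contributions from the points of $\PP^1$ where $\delta=0$. So the associated vector bundle stack $\mathfrak E$ and the relative intrinsic normal cone $\mathfrak C\subset\mathfrak E$ both factorize. The virtual class is $0^!_{\mathfrak E}[\mathfrak C]$ \cite{BF,Kr,Ma}, and its dimension is $\nu+\sum(1-|F|)$, summed over the markings.

Introduce a variable $t_F$ of degree $1-|F|$ for each type. Weight the virtual class by $q^\beta$ and by $t_F$ for each marking, except that a marking in the sector $h_i$ has weight $x_i+t_{h_i}$. Let $\mathcal V^W(t)$ be the push-forward to $\cL$ of the weighted sum.

\begin{proposition}\label{vir}
We have $\mathcal V^W(t)=[\Exp P(t)]$, where $P(t)$ is homogeneous of degree zero, has coefficients in $\cP$, and satisfies
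\[
P(t)=P_{a^W}+\sum_Ft_FP_F+O(t^2),\qquad P_F\equiv\tilde O_F\bmod\m\cP.
\]
Here $a^W$ is as in Theorem \ref{polynomiality}(i).
\end{proposition}
\begin{proof}
By Lemma \ref{exp}, $[\mathfrak C]$ is the exponential of a primitive cycle on $\mathfrak E$. Maps without bubbles are unobstructed. So the components of this cycle which do not lie over the bubble locus are pulled back from $\cG^0$.

Suppose that the primitive cycle is a pull-back below level $d$. By Lemma \ref{homotopy}, its part at level $d$ differs from a pull-back by the boundary of a homogeneous relation over the bubble locus. The flow of that relation removes the difference. It does not change the lower levels, and it changes the higher levels only over the bubble locus. By induction and Lemma \ref{flow}, the virtual class is the exponential of a primitive cycle on $\cG$. Off the bubble locus, this cycle is the primitive part of the fundamental cycle. Proper push-forward commutes with $\star$, so we obtain $P(t)$. The virtual dimension shows that $P(t)$ has degree zero.

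The terms without bubbles are $O_0+\sum q_iO_i$ for $Y$, or $O_0+\sum x_iO_i$ for $X$, together with $\sum t_F\tilde O_F$. A term with bubbles which maps onto $O$ either has weight in $\wt(O)\cdot(Q)$ or carries at least two markings. This proves the congruence for $P_F$.

At $t=0$ only cycles of degree zero can occur. In that case bubbles lie over the singular locus of $Z$, so they do not contribute to $O_0$. Hence $P(0)=P_{a^W}$, with $a^W$ of the stated form.
\end{proof}

\subsection{The moving lemma}
We now show that every deformation of $P_{a^W}$ is realized by insertions. In this subsection $a=a^W$.

\begin{lemma}\label{span}
Every homogeneous element of $\cP$ has the form $\sum t_FP_F+\pd_{P_a}\omega$. Here $t_F\in\Lambda_W[\lambda,z]$, and both $\sum t_FP_F$ and $\omega$ are homogeneous $\m$-adically convergent sums.
\end{lemma}
\begin{proof}
By successive approximation it suffices to work modulo $\m$. The maps $J_{n+1}\to J_n$ are torsors under vector bundle stacks. The stack $J_0$ has the same cycles and functions as the union of $D_W$ and the twisted sectors, and a twisted sector is a vector bundle over $BC_G(h)$. By Lemma \ref{homotopy}, every cycle on $J_n$ is a combination of types plus a boundary.

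It remains to lift these boundaries. Let $(S,\varphi)$ be a relation on $J_n$, with boundary $\sum n_jS_j$. Regard $\varphi$ as a function on $O_S$ and put $\omega=\wt(O_S)(O_S,\varphi)$. We claim that
\[
\pd_{P_a}\omega\equiv\sum n_j\tilde O_{S_j}\bmod\m\cP.
\]
Each component of $O_S\star\Exp P_a$ is the birational image of the closure in $\cG$ of its generic lift, with markings only at the stacky points. So we may compute the boundary on $\cG$ and push it forward.

Modulo $\m$ the computation simplifies. For $Y$ we may replace $a_i$ by $q_i$ and discard the boundary components with bubbles, as in the proof of Proposition \ref{vir}. For $X$ we may replace $a_i$ by $0$; then there is at most one marking, and there are no bubbles. In both cases $\Exp P_a$ becomes the fundamental cycle of the space of untwisted maps $\PP^1\to\cW$, weighted by $q^\beta$.

Thus, after translating the distinguished point to $w=0$, the relation $\omega\star\Exp P_a$ becomes the weighted pull-back of $(S,\varphi)$ to $\cU$. The jet map is smooth, so the boundary is the weighted pull-back of $\sum n_jS_j$. Its primitive part is $\sum n_j\tilde O_{S_j}$, as claimed.
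\end{proof}

\begin{proposition}\label{move}
Let $O'_k$ be finitely many primitive integral cycles, and put $\deg b_k=-\deg O'_k$. There are homogeneous power series $t_F(b)$ without constant term such that
\[
\mathcal V^W(t(b))=\Big[\Exp\Big(P_a+\sum_kb_kO'_k\Big)\Big].
\]
The series $t^W=\sum_Ft_F(b)[F]$ satisfies Theorem \ref{polynomiality}(ii). If $O'_k=O_F$ for a type $F$ of $W$, we can arrange that $\wt(O_F)\,t_k^W\equiv[F]\bmod\m$.
\end{proposition}
\begin{proof}
Suppose that flows have changed $P_a+\sum b_kO'_k$ into a cycle $P'$ with $P'\equiv P(t(b))$ modulo $(b)^j$. This holds for $j=1$ with $t=0$. Each coefficient of order $j$ in $P'-P(t(b))$ is homogeneous and lies in $\cP$ after multiplication by a monomial in $q$. By Lemma \ref{span}, the part of order $j$ equals $\sum t'_FP_F+\pd_{P_a}\omega$.

Add $t'_F$ to $t_F$, and apply the flow of $-\omega$ to $P'$. The congruence now holds modulo $(b)^{j+1}$, and the class of $\Exp P'$ is unchanged by Lemma \ref{flow}. This constructs $t(b)$. The last statement follows from $P_F\equiv\tilde O_F$.
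\end{proof}

\subsection{Based maps}
Take $v$ with $\delta(v)\ne0$. Let $\mathcal Q_s$ be the affine scheme of polynomial maps $f:\A^1\to Z$ with $w^{-s}f(w)\to v$ as $w\to\infty$. The subgroup $\lambda=sz$ of $\bT$ acts on it, with the single fixed point $w^sv$. Thus equivariant Chow classes on $\mathcal Q_s$ have integrals in $\C[z^{\pm1}]$, defined by localization.

Composition with $Z\to\cZ$ gives an equivariant map $j:\mathcal Q_s\to\cL_d$, where $d=s\deg\delta$. Its fibres parametrize lifts along the smooth morphism $Z\to\cZ$, with prescribed value at $\infty$ after twisting by $w^{-s}$. So $j$ has the perfect relative obstruction theory $R\Gamma(\PP^1,f^*\mathfrak g(-\infty))$, with $\mathfrak g$ twisted in the same way. Let $j^!$ be the virtual pull-back \cite{Ma}. It does not involve $W$.

\begin{lemma}\label{based}
We have $\int_{\mathcal Q_s}j^!\,\mathcal V^W(t)=c_s^W\big(\tau_W+\sum t_F[F]\big)$.
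\end{lemma}
\begin{proof}
Let $W_s\to\PP^1$ be the bundle with fibre $W$ glued by $w^{-s}\in T$. The stack $\mathcal Q_s\times_\cL\cG$ parametrizes stable sections of $W_s$ through $v$ at $\infty$, with the prescribed conditions at the markings. The triangle $\mathfrak g\to T_W\to T_\cW$ makes its usual obstruction theory compatible with those of $j$ and $\cG$. Virtual pull-backs are functorial and commute with proper push-forward \cite{Ma}. So the left side is the generating series of these based sections with insertions $\tau=\tau_W+\sum t_F[F]$.

Apply virtual localization. A fixed stable section consists of $w\mapsto w^sv$, with possibly one marking or a $T$-fixed stable map attached at $o$ over $w=0$. The section has weight $q^{E/z}|_{o,\lambda=sz}$ and normal bundle $\bigoplus\mathcal O(\mu_js)$. Its based deformations have Euler class $\prod(\mu_js)!\,z^{\mu_js}$. A single marking contributes $\tau|_o/z$. For an attached stable map, moving and smoothing the node contribute $1/z(z-\psi)$. By the string equation the total is $\varpi_s(M(\tau)1)$.
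\end{proof}

\begin{proof}[Proof of Theorem \ref{polynomiality}]
The space $Y\setminus D_Y$ is open in $X$, so its equivariant Chow group is generated over $\C[\lambda]$ by $1$. Hence $H_Y^{\rm alg}$ is generated by $1$ and the classes of types. The same is clear for $H_X$. For each of $X$ and $Y$, choose types whose classes form a basis of $H_W^{\rm alg}$ together with $1$. Let the $O'_k$ be the cycles $O_F$ of all the chosen types, and define
\[
c_s(a,b)=\int_{\mathcal Q_s}j^!\Big[\Exp\Big(P_a+\sum_kb_kO'_k\Big)\Big].
\]
Only products of at most $s\deg\delta$ primitive cycles contribute, so this is a polynomial in $a$ and $b$. Proposition \ref{move} and Lemma \ref{based} give the required identity for both $W$. Property (i) is contained in Proposition \ref{vir}, and (ii) and (iii) in Proposition \ref{move}.
\end{proof}

\end{document}
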